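\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\title[Self-dual metrics of negative type]{On a construction of self-dual metrics of negative type on simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\PP}{\mathbf P}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\oP}{\ol{\mathbf P}{}^2}
\newcommand{\proofend}{\hfill$\square$}
\newcommand{\vsp}{\vspace{3mm}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
We construct a self-dual metric of negative scalar curvature on a manifold homeomorphic to the connected sum of four complex projective planes. Its twistor space is diffeomorphic to those of Joyce metrics, but contains no divisor.
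The construction also gives self-dual metrics on infinitely many exotic K3 surfaces. It shows that every simply connected 4-manifold with $3\tau\ge 2\chi$, subject to the $11/8$-inequality in the spin case, is homeomorphic to a self-dual manifold.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about self-dual metrics on closed simply connected 4-manifolds, and first of all on the connected sum $4\PP^2$ of four complex projective planes.
The twistor spaces of the Joyce metrics \cite{J} on $4\PP^2$ were described by Honda \cite{H1} through their anticanonical systems.
Such descriptions rest on the positivity of the scalar curvature, which on $4\PP^2$ forces the half-anticanonical system to contain a pencil \cite{P}.
It is a basic question whether this positivity is automatic.
For $n\ge5$ it is not automatic on $n\PP^2$, by LeBrun and Maskit \cite{LM}. For $n\le 4$ no self-dual metric of non-positive scalar curvature has been known (see the introduction of \cite{HK}).

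Our first purpose is to show that the topology of $4\PP^2$ does not force positivity.
{\em There is a self-dual metric of negative scalar curvature on a manifold homeomorphic to $4\PP^2$, and its twistor space has algebraic dimension zero} (Theorem \ref{thm-4}).
It follows that either the space of self-dual metrics on $4\PP^2$ is disconnected, or $4\PP^2$ has an exotic smooth structure.

Our second purpose is a general existence theorem. Write $\chi$ for the Euler characteristic and $\tau=b_+-b_-$ for the signature.
Taubes \cite{T1} proved that any closed oriented 4-manifold becomes self-dual after adding enough copies of $\PP^2$, with no estimate for their number.
The smallest known indefinite simply connected examples are $10\PP^2\#\oP$, due to Rollin and Singer \cite{RS}, and the K3 surface with reversed orientation. Connected sums of these have $b_+\ge(19/3)b_-$.
We prove the following.
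\begin{itemize}
\item {\em Every closed simply connected smooth 4-manifold with $3\tau\ge2\chi$, that is with $b_+\ge 5b_-+4$, is homeomorphic to a self-dual manifold}, provided that $b_2\ge(11/8)\tau$ if it is spin (Theorem \ref{thm-all}). This includes $9\PP^2\#\oP$.
\item {\em Infinitely many exotic K3 surfaces carry anti-self-dual metrics} (Theorem \ref{thm-exotic}).
\item {\em The standard smooth manifold $n\PP^2\#m\oP$ carries a self-dual metric if $n\ge5m+15$} (Theorem \ref{thm-std}).
\end{itemize}

The method is a Kummer construction. We take a flat circle bundle over a closed hyperbolic 3-orbifold, divide it by an involution with isolated fixed points, and resolve the singularities by Eguchi--Hanson spaces.
Kummer constructions of self-dual metrics were introduced by LeBrun and Singer \cite{LS2}, and Honda and Itoh \cite{HI} used one to obtain metrics of positive scalar curvature on $4\PP^2$.
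Conformally flat orbifolds of negative scalar curvature are resolved in \cite{LM}. Products of a circle with hyperbolic knot complements were used by Taubes \cite{T3} to build approximately anti-self-dual metrics.
The present construction depends on two further points.
First, when the 3-orbifold is closed, its rigidity and the simple connectivity of the resolution together kill the obstruction to gluing.
Second, hyperbolic 3-orbifolds with simply connected resolution exist in abundance, even with the least possible number of fixed points.

Section 2 contains the differential geometry. Sections 3 and 4 give two constructions of the hyperbolic orbifolds, and Section 5 combines them. The result on $4\PP^2$ needs only Sections 2 and 3.
For the standard theorems of 4-manifold topology (those of Rokhlin, Wall, Freedman and Donaldson, and the basic facts on elliptic surfaces and Seiberg--Witten invariants) we refer to \cite{GS}.

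\section{Resolution of some conformally flat orbifolds}
All 4-dimensional orbifolds below are compact and oriented, and their singularities are modeled on $\RR^4/\pm1$.
A metric is self-dual if $W_-=0$. It is of {\em negative type} if it is conformal to a metric of negative scalar curvature.
Let $D$ be the linearization of $W_-$ at a self-dual metric. The metric is called {\em unobstructed} if the formal adjoint $D^*$ has trivial kernel. This condition is conformally invariant.
We begin by quoting the gluing theorem. It is due to Donaldson--Friedman \cite{DF} and Floer \cite{Fl} for manifolds, and to LeBrun--Singer \cite{LS2} and Kovalev--Singer \cite{KS} (completed in \cite{AV}) for orbifolds. See also \cite[Theorem 4.2 and Proposition 5.1]{LM}.

\begin{prop}\label{prop-glue}
(i) Let $M$ be a connected sum of finitely many unobstructed self-dual orbifolds, formed at pairs of points which are both smooth or both singular.
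Then $M$ has a sequence of self-dual conformal structures which converge to the given ones, in $C^2$ on compact subsets of the complement of these points.
(ii) The Fubini--Study metric on $\PP^2$ is unobstructed. So is the self-dual metric on the weighted projective plane $\PP(1,1,2)$ obtained by conformally compactifying the Eguchi--Hanson metric.
\end{prop}

Let $H^3$ be the hyperbolic space of curvature $-1$, and let $S^1=\RR/\ZZ$ be the circle of length one, with coordinate $t$.
A {\em point reflection} is an isometry of $H^3$ which fixes a point and has differential $-1$ there. It reverses the orientation.
Let $\Gamma$ be a discrete cocompact group of isometries of $H^3$, with orientation character $\epsilon:\Gamma\ra\{\pm1\}$. Let $\rho:\Gamma\ra O(2)={\rm Isom}(S^1)$ be a homomorphism with $\det\rho=\epsilon$.
We call the pair $(\Gamma,\rho)$ {\em admissible} if
\begin{itemize}
\item[(a)] the stabilizer of any point of $H^3$ is either generated by a point reflection, or is a group of rotations on which $\rho$ is injective;
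\item[(b)] $\Gamma$ is generated by its point reflections.
\end{itemize}
We write $k$ for the number of $\Gamma$-orbits of centers of point reflections in $\Gamma$. By (b) we have $k>0$.

For an admissible pair put
$$
W=(H^3\times S^1)/\ker\epsilon,\qquad O=(H^3\times S^1)/\Gamma .
$$
The group $\Gamma$ preserves the orientation of $H^3\times S^1$, and we give $O$ either orientation.
By (a), $W$ is a closed manifold, and $O$ is its quotient by an involution.
A reflection of $S^1$ has two fixed points, so this involution has exactly $2k$ fixed points.
The product metric on $O$ is conformally flat and has scalar curvature $-6$.
Let $M(\Gamma,\rho)$ be the smooth manifold obtained by attaching a copy of $\PP(1,1,2)$ at each singular point of $O$. Thus each singular point is replaced by a sphere of self-intersection $+2$.

\begin{thm}\label{thm-res}
Let $(\Gamma,\rho)$ be admissible. Then we have the following.
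(i) $M(\Gamma,\rho)$ is simply connected, with $\chi=3k$ and $\tau=2k$. Hence $k=2m+2$ for some integer $m\ge0$, and $(b_+,b_-)=(5m+4,m)$.
(ii) $M(\Gamma,\rho)$ has a self-dual metric of negative type.
(iii) The same is true of the connected sum of $M(\Gamma,\rho)$ with any finite number of manifolds, each of which either comes from an admissible pair or has an unobstructed self-dual metric.
\end{thm}

The main point is that $O$ is unobstructed. We prove this in two lemmas.
Let $\tilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to $H^3\times\RR$. It is an extension of $\Gamma$ by the group $\langle z\rangle$, where $z$ is the translation $t\mapsto t+1$.
Regard $H^3$ as a hyperboloid in $\RR^{3,1}$, and $S^4$ as the space of null lines in $\RR^{3,1}\oplus\RR^2$.
The map $(x,t)\mapsto[x,\cos t,\sin t]$ is a conformal local diffeomorphism $H^3\times\RR\ra S^4$. So the Lie algebra of conformal Killing fields of $H^3\times\RR$ is
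\begin{equation}\label{eq-g}
\mathfrak g=\mathfrak{so}(5,1)=\mathfrak{so}(3,1)\oplus\RR_\epsilon\oplus(\RR^{3,1}\otimes\RR^2).
\end{equation}
This is a decomposition of $\tilde\Gamma$-modules. Here $\RR_\epsilon$ is the line spanned by $\partial/\partial t$, on which the group acts through $\epsilon$.

\begin{lemma}\label{lemma-coh}
For an admissible pair we have $H^2(\tilde\Gamma,\mathfrak g)=0$.
\end{lemma}

\noindent Proof.
The element $z$ acts trivially on the first two summands of \eqref{eq-g}. On the third it acts by rotating $\RR^2$ through the angle $1\notin2\pi\ZZ$, so $z-1$ is invertible there. Hence
$$
H^0(\langle z\rangle,\mathfrak g)=\mathfrak{so}(3,1)\oplus\RR_\epsilon,\qquad
H^1(\langle z\rangle,\mathfrak g)=(\mathfrak{so}(3,1)\otimes\RR_\epsilon)\oplus\RR .
$$
The twist in the second formula appears because a lift of $\gamma\in\Gamma$ conjugates $z$ to $z^{\epsilon(\gamma)}$.
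By the Hochschild--Serre spectral sequence it suffices to show the vanishing of
$$
H^2(\Gamma,\mathfrak{so}(3,1)),\quad H^1(\Gamma,\mathfrak{so}(3,1)\otimes\RR_\epsilon),\quad H^2(\Gamma,\RR_\epsilon),\quad H^1(\Gamma,\RR).
$$
Take a torsion-free normal subgroup $\Gamma'$ of finite index in $\Gamma$, contained in $\ker\epsilon$.
Then $H^3/\Gamma'$ is a closed oriented hyperbolic manifold. We have $H^1(\Gamma',\mathfrak{so}(3,1))=0$ by the Calabi--Weil rigidity theorem \cite{W}, and then $H^2(\Gamma',\mathfrak{so}(3,1))=0$ by Poincar\'e duality.
Restriction to $\Gamma'$ is injective on cohomology with real coefficients, so the first two groups vanish.
The fourth group vanishes because, by (b), $\Gamma$ is generated by elements of finite order.
The third is dual to the fourth, by Poincar\'e duality on $H^3/\Gamma'$ with its action of $\Gamma/\Gamma'$.
\proofend

\vsp
The principle that this cohomology controls the obstruction of a conformally flat metric is not new; it goes back to Eastwood and Singer (cf.\ \cite{LM}). We give a direct proof.

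\begin{lemma}\label{lemma-unob}
For an admissible pair the orbifold $O$ is unobstructed.
\end{lemma}

\noindent Proof.
Let $U=U^a{}_{bcd}$ be an anti-self-dual tensor field with the symmetries of a Weyl tensor, such that $D^*U=0$. We lift it to $H^3\times\RR$.
For $\xi\in\mathfrak g$ define an anti-self-dual 2-form by
\begin{equation}\label{eq-alpha}
\alpha(\xi)_{cd}=U^a{}_{bcd}\nabla_a\xi^b-2(\nabla_aU^a{}_{bcd})\,\xi^b .
\end{equation}
If the metric is multiplied by $e^{2\varphi}$, then $\nabla_aU^a{}_{bcd}$ increases by $\varphi_aU^a{}_{bcd}$, and $U^a{}_{bcd}\nabla_a\xi^b$ increases by $2\varphi_aU^a{}_{bcd}\xi^b$. So $\alpha(\xi)$ is conformally invariant.
The equation $D^*U=0$ is also conformally invariant. Hence we may compute locally with a flat metric, for which the equation reads $\partial^a\partial^dU_{abcd}=0$.

Put $C_{bcd}=\partial^aU_{abcd}$, and let $A^{ab}$ be the skew part of $\partial^a\xi^b$.
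The tensors $U$ and $C$ are trace-free. The symmetric part of $\partial^a\xi^b$ is a multiple of the metric, and each term of $\partial^d\partial^a\xi^b$ contains the metric as a factor. Therefore
$$
\partial^d\alpha(\xi)_{cd}=C_{cbd}A^{db}-2C_{bcd}A^{db}.
$$
Contracting the identity $C_{bcd}+C_{cdb}+C_{dbc}=0$ with $A^{db}$ shows that the right-hand side is zero.
So $\alpha(\xi)$ is co-closed, and being anti-self-dual it is closed.

Thus $\alpha$ is a closed $\tilde\Gamma$-equivariant 2-form with values in $\mathfrak g^*$. We identify $\mathfrak g^*$ with $\mathfrak g$ by the Killing form $\langle\,,\rangle$.
Since $\tilde\Gamma$ acts properly on a contractible manifold, the equivariant forms compute $H^*(\tilde\Gamma,\mathfrak g)$.
By Lemma \ref{lemma-coh} we have $\alpha=d\eta$ with $\eta$ equivariant. Stokes' theorem gives
\begin{equation}\label{eq-stokes}
\int_O\langle\alpha\wedge\alpha\rangle=0 .
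\end{equation}

To compute the integrand at a point, take flat coordinates centered there. Then $\mathfrak g$ is the sum of the translations, the rotations $\mathfrak{so}(4)$, the dilations, and the fields with quadratic coefficients.
The Killing form pairs the first summand with the last one, is definite on each of the other two, and has no other components.
At the origin, \eqref{eq-alpha} vanishes on the dilations and on the quadratic fields, and its restriction to $\mathfrak{so}(4)$ is $U$.
So only $\mathfrak{so}(4)$ contributes to the integrand. As $\alpha$ is anti-self-dual, the integrand is $c\,|U|^2d{\rm vol}$ for a universal constant $c\neq0$.
Now \eqref{eq-stokes} gives $U=0$.
\proofend

\vsp\noindent
Proof of Theorem \ref{thm-res}.
(i) The resolution replaces cones over $\RR\PP^3$ by simply connected disc bundles. So $\pi_1(M(\Gamma,\rho))$ is the fundamental group of the topological space $O=(H^3\times\RR)/\tilde\Gamma$.
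By Armstrong's theorem \cite{Ar}, this is the quotient of $\tilde\Gamma$ by the subgroup generated by the elements having a fixed point.
Every lift of a point reflection acts on $\RR$ as a reflection, and so has a fixed point. The element $z$ is a product of two such lifts. By (b) these lifts generate $\tilde\Gamma$, and hence $M(\Gamma,\rho)$ is simply connected.

We have $\chi(W)=0$ because $\partial/\partial t$ has no zeros, and $\tau(W)=0$ because $W$ is conformally flat.
The involution has $2k$ isolated fixed points, so $\chi(O)=k$, and $\tau(O)=0$ by the $G$-signature theorem.
Each of the $2k$ spheres adds one to $\chi$ and one to $\tau$. This proves (i).

(ii), (iii) Self-dual metrics exist by Lemma \ref{lemma-unob} and Proposition \ref{prop-glue}, applied to all the summands at once.
Let $u$ be a function on $O$ which is $0$ within distance $\delta$ of the gluing points and $1$ beyond distance $2\delta$, with $0\le u\le1$ and $|du|\le2/\delta$.
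If $s$ denotes the scalar curvature, then
$$
\int_O(6|du|^2+su^2)\,d{\rm vol}\longrightarrow-6\,{\rm vol}(O)\qquad(\delta\ra0).
$$
Fix $\delta$ such that the integral is negative. By the convergence in Proposition \ref{prop-glue}, it is still negative for suitable glued metrics.
Then the conformal Laplacian has a negative first eigenvalue, and rescaling by the square of the first eigenfunction gives negative scalar curvature.
\proofend

\begin{rmk}{\rm
The length of the circle matters. For length $2\pi$ the last summand of \eqref{eq-g} can contribute. This agrees with the $2\pi$-periodic solutions of $D^*U=0$ which Ache and Viaclovsky \cite{AV} found on hyperbolic cylinders.}
\end{rmk}

\section{Twistor spaces without divisors over a homotopy $4\PP^2$}
In this section we construct an admissible pair for each value of $m$. The case $m=0$ will give the following.

\begin{thm}\label{thm-4}
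There is a smooth 4-manifold $M$ homeomorphic to $4\PP^2$ with a self-dual metric $g$ of negative scalar curvature. If $Z$ is its twistor space, the following hold.
(i) $Z$ contains no divisor. In particular its algebraic dimension is zero.
(ii) $Z$ is diffeomorphic to the twistor space of any Joyce metric on $4\PP^2$.
(iii) In the space of self-dual metrics on $M$, the connected component of $g$ consists of metrics of negative type.
\end{thm}

We use three facts about hyperbolic 3-manifolds.

\begin{prop}\label{prop-hyp}
(i) {\rm(Thurston \cite{Th}; see \cite[Appendix B]{BP})} Let $Q$ be a compact orientable 3-manifold whose interior is complete hyperbolic of finite volume. Attach a solid torus to each boundary torus, and give the core of the $i$-th one the cone angle $2\pi/p_i$. If all the integers $p_i$ are large, the resulting closed orbifold is hyperbolic.
(ii) {\rm(Dinkelbach--Leeb \cite{DL})} A smooth involution of a closed hyperbolic 3-orbifold preserves some hyperbolic metric.
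(iii) {\rm(Myers \cite{My}, with Thurston's hyperbolization theorem)} Any non-empty link in a closed connected 3-manifold, orientable or not, is homotopic to a link whose complement is complete hyperbolic of finite volume.
\end{prop}

In \cite{DL}, (ii) is proved for finite group actions on closed hyperbolic manifolds. The version above follows by passing to a finite characteristic manifold cover.

\begin{lemma}\label{lemma-mazur}
For every $m\ge0$ there is an admissible pair with $k=2m+2$.
\end{lemma}

\noindent Proof.
We proceed in three steps. The use of curves homotopic to a generator of the fundamental group follows Mazur's construction of contractible 4-manifolds.

\vsp\noindent
$\bullet$ {\bf Step 1} (A link in a non-orientable manifold).
Let $N$ be the non-orientable $S^2$-bundle over the circle. Then $\pi_1(N)=\ZZ$, and the orientation character is reduction modulo 2.
By Proposition \ref{prop-hyp} (iii) there is a link $c_0\cup\cdots\cup c_m$ in $N$ with hyperbolic complement, such that each $c_i$ represents $1\in\ZZ$. Let $Q$ be its exterior.
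Since $c_i$ reverses the orientation, the $i$-th boundary component of $Q$ is a Klein bottle. We write it as the quotient of the $(u,v)$-plane by the group generated by
$$
\mu_i(u,v)=(u,v+1),\qquad a_i(u,v)=(u+1,-v).
$$
Here $\mu_i$ is the meridian, and $a_i$ is homotopic to $c_i$ in $N$.

\vsp\noindent
$\bullet$ {\bf Step 2} (Cyclic covers and filling).
Let $N_r\ra N$ be the connected $r$-fold cover, and let $Q_r$ be the inverse image of $Q$. It again has $m+1$ boundary components.
Let $p$ be odd. Then $Q_{2p}$ is the orientation cover of $Q_p$. On each of its boundary tori we have $u\in\RR/2p\ZZ$ and $v\in\RR/\ZZ$, and the deck involution is $(u,v)\mapsto(u+p,-v)$.
Let $Y$ be the closed manifold obtained from $Q_{2p}$ by attaching solid tori $D^2\times\RR/\ZZ$ in which the $u$-circles bound discs.
The deck involution extends over each solid torus by $(w,v)\mapsto(-w,-v)$. This gives an orientation-reversing involution $\iota$ of $Y$ with exactly $2m+2$ fixed points.

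The covering $Q_{2p}\ra Q_2$ extends to an orbifold covering from $Y$ onto the orbifold obtained by filling $Q_2$ along its $u$-circles, with cone angle $2\pi/p$ along the cores.
So by Proposition \ref{prop-hyp} (i), $Y$ is hyperbolic if $p$ is large. By (ii) of the same proposition we may assume that $\iota$ is an isometry.

\vsp\noindent
$\bullet$ {\bf Step 3} (The group).
Let $\Gamma$ be the orbifold fundamental group of $Y/\iota$, and let $\rho(\gamma)$ be the map $t\mapsto\epsilon(\gamma)t$.
Then (a) holds and $k=2m+2$.
For (b), let $G$ be the quotient of $\Gamma$ by the subgroup generated by all point reflections. This subgroup is normal.
The orbifold $Y/\iota$ is the union of $Q_p$ and $m+1$ pieces $(D^2\times\RR/\ZZ)/\iota$. The group of each piece is an infinite dihedral group generated by two point reflections.
By van Kampen's theorem, $G$ is therefore obtained from $\pi_1(Q_p)$ by killing the groups $\langle\mu_i,a_i^p\rangle$ of all boundary components.
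Killing the meridians gives $\pi_1(N_p)=p\ZZ$, and this group is generated by $a_0^p$. Hence $G$ is trivial.
\proofend

\vsp\noindent
Proof of Theorem \ref{thm-4}.
Let $M=M(\Gamma,\rho)$ for a pair with $k=2$.
By Theorem \ref{thm-res}, $M$ is simply connected, has $(b_+,b_-)=(4,0)$, and carries a self-dual metric $g$ of negative scalar curvature.
By the theorems of Donaldson and Freedman it is homeomorphic to $4\PP^2$.

(i) Gauduchon \cite{Ga} proved that the twistor space of a compact self-dual manifold of negative type contains no divisor. A non-constant meromorphic function would have a polar divisor, so the algebraic dimension is zero.

(ii) By Wall's theorem there is an h-cobordism from $M$ to $4\PP^2$. The bundle $\Lambda^-$ of anti-self-dual 2-forms on $M$ extends over it.
The restriction of the extension to $4\PP^2$ has $w_2=w_2(4\PP^2)$ and $p_1=3\tau-2\chi$. These classes determine an $SO(3)$-bundle on a closed simply connected 4-manifold, so the restriction is the bundle $\Lambda^-$ of $4\PP^2$.
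The sphere bundle of the extension is thus a simply connected 7-dimensional h-cobordism between the two twistor spaces. By Smale's theorem they are diffeomorphic.

(iii) The first eigenvalue of the conformal Laplacian depends continuously on the metric. So it suffices to show that $M$ has no scalar-flat self-dual metric.
By the formula
$$
2\chi-3\tau=\frac1{4\pi^2}\int_M\Big(2|W_-|^2+\frac{s^2}{24}-\frac{|{\rm Ric}_0|^2}{2}\Big)d{\rm vol}
$$
such a metric would be Ricci-flat. Then $\Lambda^-$ would be flat, hence trivialized by parallel forms. This contradicts $b_-=0$.
\proofend

\begin{rmk}{\rm
We have not determined whether $M$ is diffeomorphic to $4\PP^2$. If it is, then by (iii) the metric $g$ and the Joyce metrics lie in different components of the space of self-dual metrics. If it is not, $M$ is an exotic simply connected definite 4-manifold.
The construction says nothing about $n\PP^2$ for $n\le3$, where $2\chi>3\tau$.}
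\end{rmk}

\section{Self-dual metrics on exotic elliptic surfaces}
Lemma \ref{lemma-mazur} does not control the parity of the intersection form or the smooth type. In this section we give a second construction which controls both.
Let $E(r)$ be the simply connected relatively minimal elliptic surface with $\chi=12r$ and without multiple fibers, so that $E(2)$ is the K3 surface. A bar denotes reversal of the orientation.

\begin{thm}\label{thm-exotic}
Let $M_0$ be either $\ol{E(2j)}$ with $j\ge1$, or $n\PP^2\#m\oP$ with $m\ge3$ odd and $n\ge5m+4$.
Then infinitely many pairwise non-diffeomorphic smooth manifolds homeomorphic to $M_0$ carry self-dual metrics of negative type.
\end{thm}

These manifolds will be obtained by logarithmic transformations along braided tori, similar to the tori of Fintushel and Stern \cite{FS}.
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$, and let $h$ be a hyperelliptic involution. Thus $h$ has $2g+2$ fixed points and $\Sigma/h$ is a sphere.
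Choose four distinct marked points $x_1,\,x_1'=h(x_1),\,x_2,\,x_2'=h(x_2)$, and let $\Sigma^\circ$ be their complement.
We write $\psi_a$ for the Dehn twist along a curve $a$. For the facts on surfaces used in the next lemma see \cite{FLP,FM}.

\begin{lemma}\label{lemma-pa}
There is a simple closed curve $a\subset\Sigma^\circ$, bounding a disc in $\Sigma$, such that $\psi_{h(a)}^{-1}\psi_a$ is a pseudo-Anosov mapping class of $\Sigma^\circ$.
\end{lemma}

\noindent Proof.
Let $a_0$ bound a disc whose marked points are $x_1$ and $x_2$. Since $g\ge1$, the curves $a_0$ and $h(a_0)$ are not isotopic in $\Sigma^\circ$.
So $h$ acts non-trivially on the space of projective measured foliations.
The attracting foliations of pseudo-Anosov maps are dense in this space. Hence some pseudo-Anosov map $\phi$ has an attracting foliation $\mathscr F$ with $h\mathscr F\neq\mathscr F$.
The curves $a_l=\phi^l(a_0)$ bound discs in $\Sigma$ and converge to $\mathscr F$.

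We claim that $a_l$ and $h(a_l)$ fill $\Sigma^\circ$ for large $l$. Otherwise, for infinitely many $l$ there is an essential curve disjoint from both. A limit of these curves has zero intersection number with both $\mathscr F$ and $h\mathscr F$.
These two foliations are arational and uniquely ergodic, so the limit is projectively equal to each of them. This is a contradiction.
For a filling pair of curves, the product in the statement is pseudo-Anosov by Thurston's construction \cite[Theorem 14.1]{FM}.
\proofend

\vsp
From now on $s$ denotes the coordinate on the second factor of $Y_0=\Sigma\times\RR/\ZZ$. Put $\iota(x,s)=(h(x),-s)$.
This involution reverses the orientation and has $4g+4$ fixed points.
Over $0\le s\le1/2$ take the four-strand braid traced by the marked points when the disc bounded by $a$ makes one full turn. We take it to be constant near $s=0$ and $s=1/2$.
Together with its image under $\iota$ it forms an $\iota$-invariant link
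$$
L=K_1\cup K_1'\cup K_2\cup K_2',\qquad K_i'=\iota(K_i),
$$
which misses the fixed points. Each component, oriented by $s$, is homotopic to $\{{\rm pt}\}\times\RR/\ZZ$.
We orient the meridians $\mu_i$ and $\mu_i'$ as small circles in $\Sigma$. Then $\iota(\mu_i)=\mu_i'$.

The complement of $L$ fibers over the circle with the monodromy of Lemma \ref{lemma-pa}. So it is hyperbolic by Thurston's theorem on mapping tori \cite{Ot}.
Let $p_1,p_2$ be large coprime integers, and let $Y$ be the orbifold with underlying space $Y_0$ and cone angle $2\pi/p_i$ along $K_i$ and $K_i'$.
By Proposition \ref{prop-hyp}, $Y$ has a $\iota$-invariant hyperbolic metric. Let $\Gamma$ be the orbifold fundamental group of $Y/\iota$.

Since $K_i$ and $K_i'$ are homologous, there is a closed 1-form $\beta$ on $Y_0\setminus L$ with period $1/p_i$ on $\mu_i$ and $-1/p_i$ on $\mu_i'$.
Replacing $\beta$ by $(\beta-\iota^*\beta)/2$, we may assume that $\iota^*\beta=-\beta$.
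Then $\theta=dt+\beta$ is a flat connection on $(Y_0\setminus L)\times S^1$, and the involution $(y,t)\mapsto(\iota(y),-t)$ takes $\theta$ to $-\theta$.
The holonomy around $\mu_i$ and $\mu_i'$ has order exactly $p_i$. So we obtain a homomorphism $\rho:\Gamma\ra O(2)$ with $\det\rho=\epsilon$ which satisfies (a).

\begin{lemma}\label{lemma-adm}
This pair $(\Gamma,\rho)$ is admissible, with $k=4g+4$.
\end{lemma}

\noindent Proof.
It remains to check (b). The surface $s=1/4$ cuts $Y/\iota$ into two pieces, whose groups generate $\Gamma$.
The group of each piece is the orbifold fundamental group of a sphere with $2g+2$ cone points of order two and two further cone points of orders $p_1$ and $p_2$.
The generators at the first $2g+2$ points are point reflections. Killing them leaves a cyclic group of order $\gcd(p_1,p_2)=1$.
\proofend

\vsp
For this pair, $W$ is obtained from $\Sigma\times T^2$ by removing neighborhoods of the four tori $L\times S^1$ and attaching copies of $T^2\times D^2$.
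The new meridian discs are horizontal, so their boundaries are the classes $p_i\mu_i-t$ and $p_i\mu_i'+t$. Here $t$ also denotes the class of the circle factor.
We orient $W$ compatibly with $\Sigma\times T^2$, and let $X$ be the resolution of $O$ by spheres of self-intersection $-2$. Thus $\ol X=M(\Gamma,\rho)$ for the opposite orientation of $O$.

The minimal resolution of $(\Sigma\times T^2)/(h,-1)$ is $E(g+1)$.
So $X$ is obtained from $E(g+1)$ by logarithmic transformations of multiplicities $p_1,p_2$ along the images $T_1,T_2$ of $K_1\times S^1$ and $K_2\times S^1$.

\begin{lemma}\label{lemma-can}
$X$ has a symplectic form whose canonical class is $d$ times a primitive class, where $d=(g+1)p_1p_2-p_1-p_2$.
\end{lemma}

\noindent Proof.
There is a closed $\iota$-invariant orbifold 2-form $\sigma$ on $Y$ which is positive on the level surfaces of $s$. Indeed, on a finite regular manifold cover of $Y/\iota$ which factors through $Y$, we obtain such a form from an area-preserving monodromy, and we then average it.
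Let $\pi:W\ra Y$ be the projection. The form
$$
\omega=\pi^*\sigma+ds\wedge\theta
$$
is symplectic on $W$ and is invariant under the involution.
By the equivariant Darboux theorem the singular points of $O$ are symplectically $\mathbf C^2/\pm1$. They can be resolved by symplectic $(-2)$-spheres, on which the canonical class vanishes. So $X$ is symplectic, and $K_X$ is the pull-back of the rational class $K_O$.

Let $V=\ker ds\subset TY$. As a symplectic vector bundle, $TW$ is the sum of $\pi^*V$ and a trivial bundle. So $K_W=-\pi^*e(V)$.
Let $\nu\in H^2(Y_0,\mathbf Q)$ be dual to $\{{\rm pt}\}\times\RR/\ZZ$, and hence to each component of $L$. Comparing $V$ with the tangent bundle of $\Sigma$, we obtain
$$
-e(V)=\Big(2g-2+2\Big(1-\frac1{p_1}\Big)+2\Big(1-\frac1{p_2}\Big)\Big)\nu=\frac{2d}{p_1p_2}\,\nu .
$$
Let $F_i\subset X$ be the image of the core torus $\pi^{-1}(K_i)$. We identify homology and cohomology by Poincar\'e duality.
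The fibers of $\pi$ over $K_i$ and $K_i'$ have multiplicity $p_i$, so the inverse image of $F_i$ in $W$ has class $(2/p_i)\pi^*\nu$.
Since $H^2(O,\mathbf Q)$ injects into $H^2(W,\mathbf Q)$, it follows that
$$
p_1F_1=p_2F_2,\qquad p_2K_X=dF_1 .
$$
The group $H_2(X,\ZZ)$ is free and $\gcd(p_1,p_2)=1$. So $F_1=p_2f$ and $K_X=df$ for an integral class $f$.

It remains to show that $f$ is primitive.
As $E(g+1)$ is simply connected, $H_1(E(g+1)\setminus(T_1\cup T_2))$ is generated by $\mu_1$ and $\mu_2$.
The section $s=t=0$ is a sphere meeting each $T_i$ transversally at one point, so $\mu_1+\mu_2=0$.
The circle $t$ can be moved into the resolution of $(B^3\times S^1)/\pm1$, where $B^3$ is a small ball around a fixed point of $\iota$. This resolution is simply connected, as in the proof of Theorem \ref{thm-res} (i). So $t=0$.
Attaching the neighborhood of $F_2$ adds the relation $p_2\mu_2=t$. Hence $H_1(X\setminus F_1)$ has order at most $p_2$.
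On the other hand, since $X$ is simply connected, $H_1(X\setminus F_1)$ is the cokernel of the map $H_2(X)\ra\ZZ$ given by intersection with $F_1=p_2f$. Therefore $f$ is primitive.
\proofend

\vsp\noindent
Proof of Theorem \ref{thm-exotic}.
By Theorem \ref{thm-res} and Lemma \ref{lemma-adm}, $\ol X$ is simply connected with $(b_+,b_-)=(10g+9,2g+1)$. By Lemma \ref{lemma-can} it is spin if and only if $d$ is even.

If $M_0=\ol{E(2j)}$, take $g=2j-1$ and $p_1,p_2$ odd. Then $d$ is even. Put $l=0$.
If $M_0=n\PP^2\#m\oP$, take $g=(m-1)/2$, $p_1$ even and $p_2$ odd. Then $d$ is odd. Put $l=n-5m-4$.
In both cases $\ol X\#l\PP^2$ is homeomorphic to $M_0$, by the classification of indefinite forms and Freedman's theorem. It has a self-dual metric of negative type by Theorem \ref{thm-res}.

Let $e$ be the sum of the exceptional classes of $X\#l\oP$. Since $b_+(X)\ge3$, Taubes' theorem \cite{T2} and the blow-up formula show that $K_X+e$ and $K_X-e$ are Seiberg--Witten basic classes. Their sum has divisibility $2d$.
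A given smooth manifold has only finitely many basic classes, while $d$ tends to infinity with $p_1$ and $p_2$. So infinitely many diffeomorphism types occur.
\proofend

\section{Existence of self-dual metrics when $3\tau\ge2\chi$}
We now combine the two constructions. For a simply connected 4-manifold we have $3\tau-2\chi=b_+-5b_--4$.

\begin{thm}\label{thm-all}
Let $M_0$ be a closed, oriented, simply connected smooth 4-manifold with $3\tau\ge2\chi$. If $M_0$ is spin, assume also that $b_2\ge(11/8)\tau$.
Then $M_0$ is homeomorphic, preserving the orientation, to a smooth manifold with a self-dual metric of negative scalar curvature.
\end{thm}

\noindent Proof.
Put $(b_+,b_-)=(n,m)$, so that $n\ge5m+4$.
By the theorems of Donaldson and Freedman, it suffices to realize $(n,m)$ and the parity of the intersection form.

Suppose that $M_0$ is not spin. If $m\equiv3\pmod4$, we apply Theorem \ref{thm-exotic}.
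Otherwise take the pair of Lemma \ref{lemma-mazur}. The signature $4m+4$ of $M(\Gamma,\rho)$ is not divisible by 16, so this manifold is not spin by Rokhlin's theorem.
By Theorem \ref{thm-res}, $M(\Gamma,\rho)\#(n-5m-4)\PP^2$ is the required manifold.

Suppose that $M_0$ is spin, so that $\tau=16j$. The two inequalities in the statement say that $3j\le m\le4j-1$.
So $r=4j-m$ satisfies $1\le r\le j$, and we can write $j=j_1+\cdots+j_r$ with all $j_i\ge1$.
Section 4 gives admissible pairs whose manifolds are spin with $\tau=16j_i$ and $b_-=4j_i-1$.
Their connected sum is spin with $\tau=16j$ and $b_-=m$, and Theorem \ref{thm-res} (iii) applies to it.
\proofend

\vsp
The extra assumption in the spin case is the inequality of the $11/8$-conjecture, which is expected to hold always.
Finally, at the cost of a bounded number of copies of $\PP^2$, we can identify the smooth structure.

\begin{thm}\label{thm-std}
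The standard smooth manifold $n\PP^2\#m\oP$ has a self-dual metric whenever $n\ge5m+15$.
\end{thm}

\noindent Proof.
Put $R=10\PP^2\#\oP$. By \cite{RS}, $\ol R$ has a scalar-flat K\"ahler metric. Such metrics on non-minimal compact surfaces are unobstructed \cite{LS1,KLP}. So $R$ has an unobstructed self-dual metric.
If $m\le3$, then $n\ge10m$, and we apply Proposition \ref{prop-glue} to $mR\#(n-10m)\PP^2$.

Let $m\ge4$, and write $m=2g+1+r$ with $g\ge1$ and $r\in\{1,2\}$.
Let $X$ be as in Section 4, and let $X'$ be the manifold obtained by the same cutting and pasting from the trivial braid.
For the trivial braid $T_1$ and $T_2$ are fibers of $E(g+1)$. So $X'$ is a simply connected elliptic surface with multiple fibers of multiplicities $p_1$ and $p_2$.
By the theorem of Mandelbaum and Moishezon (see \cite{Mo}), $X'\#\PP^2$ is diffeomorphic to a connected sum of copies of $\PP^2$ and $\oP$.

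Inserting the full turn into the braid amounts to an integral Dehn surgery along $a\times\{1/4\}$. So $X$ is obtained from $X'$ by the product of this surgery with $S^1$.
We now use an argument of Baykur and Sunukjian \cite{BS}.
The product of $S^1$ with the 2-handle of the Dehn surgery is the union of a 5-dimensional 2-handle and a 3-handle. These give a cobordism from $X'$ to $X$.
Its middle level is obtained from either end by surgery on a circle. Both ends are simply connected, so the middle level is the connected sum of either end with an $S^2$-bundle over $S^2$.
Either of the two bundles becomes $\PP^2\#2\oP$ after one blowing-up. Hence
$$
X\#\PP^2\#2\oP\simeq X'\#\PP^2\#2\oP .
$$
It follows that $\ol X\#rR$ is diffeomorphic to $(10g+9+10r)\PP^2\#m\oP$.
We have $10g+9+10r=5m+4+5r\le n$. Adding copies of $\PP^2$ and applying Theorem \ref{thm-res} (iii) finishes the proof.
\proofend

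\end{document}
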